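\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\SEP}{SEP}
\DeclareMathOperator{\STD}{STD}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\spl}{split}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[A converse to Charikar's theorem]{Earth Mover's Distance, separation modulus and a converse to Charikar's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

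\begin{abstract}
Charikar showed in 2002 that a stochastic embedding of a metric space into trees yields an embedding of its Earth Mover's Distance (equivalently, of its Lipschitz-free space) into $L_1$. We prove a converse: the stochastic tree distortion of an arbitrary metric space is bounded by a universal power of the product of its separation modulus and the $L_1$-distortion of its Lipschitz-free space. Hence a metric space embeds stochastically into trees if and only if both quantities are finite. In particular, for spaces of finite Nagata dimension and for planar graph metrics, trees account for every instance of embeddability of the Earth Mover's Distance into $L_1$. We also bound the separation modulus in terms of the $L_1$-distortion, and conclude that the two distortions are polynomially equivalent for all $n$-point metric spaces, up to a power of $\log\log n$.
\end{abstract}

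\maketitle

\section{Introduction}

This paper is concerned with the problem of deciding for which metric spaces $M$ the Lipschitz-free space $\F(M)$ is isomorphic to a subspace of $L_1$. Three biLipschitz invariants are involved:
\begin{itemize}
\item The $L_1$-distortion $c_1(\F(M))$, that is, the infimal distortion of a linear embedding of $\F(M)$ into an $L_1$-space. For finite $M$, a differentiation argument identifies it with the biLipschitz $L_1$-distortion of the Earth Mover's Distance over $M$ (see \cite{NS07,BGS23}).
\item The stochastic tree distortion $\STD(M)$ (Definition \ref{def:std}), which measures how well $M$ is approximated by random dominating trees.
\item The separation modulus $\SEP(M)$ (Definition \ref{def:sep}), which measures how well $M$ can be randomly partitioned at any one scale.
\end{itemize}
They satisfy
\begin{equation}\label{eq:known}
c_1(\F(M))\leq\STD(M)\qquad\text{and}\qquad\SEP(M)\leq4\STD(M).
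\end{equation}
The first inequality is Charikar's theorem \cite{Cha02} (see also \cite{BMSZ22}; it passes to infinite spaces by an ultraproduct argument). The second one is due to Aliaga and Medina \cite[Theorem 1.4 and its proof]{AM26}. Our results go in the opposite direction, and we group them under three headings.

\subsection*{1. From $L_1$ to trees}
Godard \cite{God10} proved that $\F(M)$ embeds \emph{isometrically} into an $L_1$-space exactly when $M$ is a subset of an $\mathbb R$-tree. The isomorphic problem has been approached through examples. Embeddings come from trees, as in the case of snowflakes and hyperbolic groups \cite{Gar25}. Obstructions have been found for Hamming cubes \cite{KN06}, for grids \cite{NS07,GO26,GORY26} and for recursively defined graphs \cite{BGS23,GO26}, by means of Fourier analysis or of Sobolev inequalities adapted to each family. Baudier and Schlumprecht asked about the existence of trees under the assumption that $\F(M)$ is isomorphic to the whole of $\ell_1$ (see \cite{MT26,AM26}). We assume only an embedding, so that no projection is available.

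\begin{theorem}\label{th:main}
There is a universal constant $p$ such that every metric space $M$ satisfies
$$\STD(M)\leq\big(2\,\SEP(M)\,c_1(\F(M))\big)^p.$$
In particular, $\STD(M)<\infty$ if and only if $\SEP(M)<\infty$ and $\F(M)$ embeds isomorphically into an $L_1$-space.
\end{theorem}

Bartal \cite{Bar96} bounded $\STD(M)$ by $\SEP(M)$ times the logarithm of the aspect ratio of $M$, and planar grids show that the logarithm is needed (see \cite{AM26}). By Theorem \ref{th:main}, the failure of $\F(M)$ to embed into $L_1$ is the only reason why losses at different scales may accumulate.

\subsection*{2. Nagata dimension and excluded minors}
The separation modulus is finite for spaces of finite Nagata dimension \cite{NS11}, and it is at most polynomial in $h$ for weighted graphs with no $K_h$ minor \cite{KPR93}. It is also finite for some spaces of infinite Nagata dimension \cite{AM26}. Theorem \ref{th:main} gives a metric solution to the embedding problem in all of these classes. For instance, $\STD(M)$ and $c_1(\F(M))$ are polynomially equivalent on planar graph metrics. For spaces with finite balls, such as finitely generated groups, an embedding even determines the isomorphism class.

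\begin{corollary}\label{cor:l1}
Let $M$ be an infinite metric space whose balls are finite. Suppose that $M$ has finite Nagata dimension or, more generally, that $\SEP(M)<\infty$. If $\F(M)$ is isomorphic to a subspace of $L_1$, then it is isomorphic to $\ell_1$.
\end{corollary}

\subsection*{3. Arbitrary finite metric spaces}
An embedding into $L_1$ comes close to controlling the separation modulus by itself. We say that $M$ is \emph{$n$-doubling} if each bounded subset of $M$ is the union of $n$ sets of at most half its diameter. Every $n$-point space is $n$-doubling.

\begin{theorem}\label{th:loglog}
If $M$ is $n$-doubling with $n\geq16$, then\footnote{The symbol $\lesssim$ denotes an inequality up to a universal constant factor.} $\SEP(M)\lesssim\big(c_1(\F(M))\log\log n\big)^4$. Consequently, there is a universal constant $q$ such that every metric space $M$ with $n\geq16$ points satisfies
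$$c_1(\F(M))\leq\STD(M)\leq\big(2\,c_1(\F(M))\log\log n\big)^q.$$
\end{theorem}

Both distortions are always $O(\log n)$ \cite{FRT04}. Theorem \ref{th:loglog} converts any lower bound $(\log n)^{\Omega(1)}$ for stochastic embeddings into trees into a lower bound $(\log n)^{\Omega(1)}$ for the Earth Mover's Distance, with no assumption on the space. We do not know whether the factor $\log\log n$ can be removed, nor whether $c_1(\F(M))<\infty$ implies $\SEP(M)<\infty$. The exponents have not been optimized.

\medskip

To prove Theorem \ref{th:main}, we represent an embedding as a measure on cuts and partition $M$ recursively. The potential function is the $\ell_2$-norm of the boundary of a cut as distributed among the current pieces. Testing the embedding against random signs, as in \cite{Kis75,NS07,BGS23} and in Dor's theorem \cite{Dor75}, shows that this potential is large as long as much remains to be partitioned. The main new ingredient is Proposition \ref{pr:split}. It finds in each piece a biLipschitz copy of a subset of a tree such that partitioning around it reduces the potential by a definite amount. Random Whitney-type partitions around a subset come from \cite{LN05}, and they were used recursively around shortest paths in \cite{AFGN22}.

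Section \ref{sec:prelim} contains definitions and auxiliary facts. Proposition \ref{pr:split} is proved in Section \ref{sec:split}, Theorem \ref{th:main} and Corollary \ref{cor:l1} in Section \ref{sec:main}, and Theorem \ref{th:loglog} in Section \ref{sec:sep}.

\section{Preliminaries}\label{sec:prelim}

All metrics are denoted by $d$, and balls $B(x,r)$ are closed. A partition is \emph{$\Delta$-bounded} if its members have diameter at most $\Delta$, and $\mathcal P(x)$ is the member of $\mathcal P$ containing $x$.

\begin{definition}[Separation modulus]\label{def:sep}
$\SEP(M)$ is the infimum of those $\sigma\geq1$ such that, for every $\Delta>0$, every finite $S\subset M$ has a random $\Delta$-bounded partition $\mathcal P$ with $\PP(\mathcal P(x)\neq\mathcal P(y))\leq\sigma d(x,y)/\Delta$ for $x,y\in S$.
\end{definition}

\begin{definition}[Stochastic tree distortion]\label{def:std}
$\STD(M)$ is the infimum of those $K\geq1$ such that every finite $S\subset M$ is the vertex set of a random weighted tree $T$ with $d_T\geq d$ and $\EE\,d_T\leq Kd$ on $S$.
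\end{definition}

Both invariants are determined by finite subsets, and $\F(S)\subset\F(M)$ isometrically for $S\subset M$. So it suffices to prove the two theorems for finite $M$. \emph{Except in the proof of Corollary \ref{cor:l1}, all metric spaces are finite from now on.} Then $\F(M)$ is the space of signed measures of total mass zero, with the norm $\norm\mu=\sup\{\mu(f):f\text{ is $1$-Lipschitz}\}$.

A \emph{weight} on $M$ assigns a number $w_{xy}\geq0$ to each unordered pair of distinct points. We write
$$\len(S)=\sum_{\{x,y\}\subset S}w_{xy}d(x,y),\qquad w(\partial S)=\sum_{x\in S,\ y\notin S}w_{xy}.$$
A \emph{dominating tree} for $S$ is a weighted tree $T$ whose vertex set contains $S$ and such that $d_T\geq d$ on $S$. Its \emph{cost} is $\sum_{\{x,y\}\subset S}w_{xy}d_T(x,y)$. We call $S$ \emph{$L$-treelike} if it has a dominating tree with $d_T\leq Ld$ on $S$. By Gupta's theorem \cite{Gup01}, the vertices outside of $S$ can be removed from a dominating tree at the price of a factor $8$ in the distances. The minimax theorem therefore gives the following standard fact.

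\begin{lemma}\label{lm:minimax}
If, for every $S\subset M$ and every weight on $S$, there is a dominating tree for $S$ with cost at most $K\len(S)$, then $\STD(M)\leq8K$.
\end{lemma}

Subsets of $M$ will also be called \emph{cuts}. A finite positive measure $\nu$ on the set of cuts is a \emph{$C$-Lipschitz cut measure} if
$$\int|1_A(x)-1_A(y)|\,d\nu(A)\leq Cd(x,y)\qquad(x,y\in M).$$
It induces one on each $S\subset M$ through the map $A\mapsto A\cap S$.

\begin{lemma}\label{lm:cuts}
If $C>c_1(\F(M))$, then there is a $C$-Lipschitz cut measure $\nu$ such that
\begin{equation}\label{eq:embedding}
\norm\mu\leq\int|\mu(A)|\,d\nu(A)\qquad(\mu\in\F(M)).
\end{equation}
\end{lemma}

\begin{proof}
Let $T:\F(M)\to L_1(\Omega)$ satisfy $\norm\mu\leq\norm{T\mu}\leq C\norm\mu$, and fix $o\in M$. Put $A_{\xi,t}=\{x:T(\delta_x-\delta_o)(\xi)>t\}$ for $(\xi,t)\in\Omega\times\mathbb R$. Then $T\mu(\xi)=\int\mu(A_{\xi,t})\,dt$, and the set of $t$ for which $A_{\xi,t}$ separates $x$ and $y$ has measure $|T(\delta_x-\delta_y)(\xi)|$. Let $\nu$ be the image of the product measure, with the cuts $\emptyset$ and $M$ omitted.
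\end{proof}

We will use the separation modulus only through the next lemma.

\begin{lemma}\label{lm:pad}
Let $P=200\SEP(M)^2$. For every $\Delta>0$ there is a random $\Delta$-bounded partition $\mathcal P$ of $M$ such that
\begin{equation}\label{eq:pad}
\PP\big(B(x,u)\not\subset\mathcal P(x)\big)\leq Pu/\Delta\qquad(x\in M,\ u>0).
\end{equation}
\end{lemma}

\begin{proof}
Put $\sigma=\SEP(M)$ and $r=\Delta/(16\sigma)$. Take a random $r$-bounded partition as in Definition \ref{def:sep}, choose a point in each member, and let $p_x$ be the law of the point chosen in the member containing $x$. Then $p_x$ is supported on $B(x,r)$, and $x\mapsto p_x(A)$ is $\sigma/r$-Lipschitz for every $A$.

Now take a random $\Delta/2$-bounded partition $\mathcal R$ as in Definition \ref{def:sep}, and an independent uniform $U\in[\frac12,1]$. The sets $\{y:p_y(A)>U\}$, $A\in\mathcal R$, are disjoint and have diameter at most $\Delta$. Since $\EE(1-p_x(\mathcal R(x)))\leq2\sigma r/\Delta=\frac18$, they cover a given point $x$ with probability at least $\frac34$. We may assume that $\sigma u/r\leq\frac18$, as \eqref{eq:pad} is trivial otherwise. Then $B(x,u)$ can only meet the sets for which $p_x(A)>\frac38$, and there are at most two such $A$. So the probability that $B(x,u)$ meets one of the sets without being contained in it is at most $8\sigma u/r$.

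Repeat this experiment independently, and assign each point to the first set that covers it. By looking at the first round in which $B(x,u)$ is met, we bound the probability in \eqref{eq:pad} by $\frac43\cdot8\sigma u/r\leq Pu/\Delta$.
\end{proof}

\section{Cut measures and subsets of trees}\label{sec:split}

In this section $Q$ is a metric space with $\diam(Q)\leq D$, and $\nu$ is a $C$-Lipschitz cut measure on $Q$, where $D>0$ and $C\geq1$. Neither \eqref{eq:embedding} nor \eqref{eq:pad} is assumed.

A \emph{walk} $\gamma$ is a finite sequence in $Q$. We denote its first point, last point and length by $\gamma^-$, $\gamma^+$ and $\ell_\gamma$. Pairs of consecutive points are its \emph{steps}. A step \emph{crosses} $A$ if exactly one of its endpoints belongs to $A$, and it \emph{lies in} $W$ if both belong to $W$. We fix a finite family $\Gamma$ of walks with weights $\omega_\gamma>0$, and give each step the weight of its walk. We also put
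$$\mu=\sum_\gamma\omega_\gamma(\delta_{\gamma^-}-\delta_{\gamma^+}),\qquad\text{and fix a number}\quad E\geq\sum_\gamma\omega_\gamma(\ell_\gamma+D),\quad E>0.$$
Given $\emptyset\neq Z\subset Q$ and $L\geq1$, call $W\subset Q$ \emph{small} if $\diam(W)\leq d(x,Z)/L$ for all $x\in W$. Let $\spl_{Z,L}(A)$ be the minimum, over small sets $W$, of the total weight of the steps that cross $A$ and do not lie in $W$.

\begin{proposition}\label{pr:split}
For every $\theta\in(0,1]$ there is $L=L(C,\theta)\leq(2C/\theta)^{O(1)}$ with the following property. If $\int|\mu(A)|\,d\nu\geq\theta E$, then there is a nonempty $L$-treelike set $Z\subset Q$ such that
$$\int\spl_{Z,L}(A)\,d\nu(A)\geq E/L.$$
\end{proposition}

We assume the hypothesis for the rest of the section, and use the constants
$$N=\frac{8C}\theta,\quad\delta=\frac\theta{640C},\quad\varepsilon=\frac\theta{128},\quad\Lambda=\frac{20NC^2}{\varepsilon^2},\quad\beta=\frac{\varepsilon^2}{CN^2},\quad\eta=\frac{\delta\beta}{320C},\quad\zeta=\frac{\eta\theta\beta}{200}.$$
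Fix $o\in Q$. By passing to complements, we may assume that no cut contains $o$. By reversing all walks if necessary, we may also assume that $\int\mu(A)_+\,d\nu\geq\theta E/2$.

We first straighten the walks. As long as a walk has a subwalk whose endpoints are at distance less than $\delta$ times its length, we replace that subwalk by a single \emph{new} step, or erase it if it is closed. Each new step is at most $2\delta$ times as long as the resulting decrease in length. So the new steps of $\gamma$ have total length at most $2\delta\ell_\gamma$, and $\mu$ is unchanged. \emph{Unless stated otherwise, walks and steps now refer to the straightened walks}, which we parametrize by arc length.

Let $\lambda(A)$ be the weight of the steps crossing $A$ plus the weight of the walks starting in $A$. Then
\begin{equation}\label{eq:lambda}
\int\lambda(A)\,d\nu\leq CE.
\end{equation}
Call $A$ \emph{regular} if $\mu(A)>0$, $\lambda(A)\leq N\mu(A)$, and the new steps crossing $A$ have weight at most $\mu(A)/40$. The \emph{mass} of a family $\mathcal U$ of regular cuts is $m(\mathcal U)=\int_{\mathcal U}\mu(A)\,d\nu\leq CE$. The family of all regular cuts has mass at least
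\begin{equation}\label{eq:regular}
\theta E/2-CE/N-80\delta CE=\theta E/4.
\end{equation}

For regular $A$, choose a set $B_A\subset Q$ of least possible diameter such that the steps crossing $A$ and not lying in $B_A$ have weight at most $\mu(A)/20$. The steps crossing $A$ have weight at least $\mu(A)$, so $s_A=\diam(B_A)$ is positive. Let $r_A$ be the integer power of $2$ in $[\Lambda s_A,2\Lambda s_A)$. We say that $Z$ \emph{captures} $A$ if $d(B_A,Z)\leq10\Lambda s_A$. For $L>10\Lambda+1$ we have
\begin{equation}\label{eq:capture}
Z\text{ captures }A\quad\Longrightarrow\quad\spl_{Z,L}(A)\geq\mu(A)/40,
\end{equation}
where $\spl$ still refers to the original walks. Indeed, a small set $W$ either is disjoint from $B_A$ or has diameter less than $s_A$. In both cases, the steps that cross $A$ and do not lie in $W$ have weight at least $\mu(A)/20$, of which at most $\mu(A)/40$ comes from new steps.

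It thus suffices to capture a large mass of cuts with one treelike set. The vertices of the tree will be groups of nearby cuts that are crossed by a common bundle of walks.

\begin{definition}[Hub]
A \emph{hub} $h$ consists of a point $a_h\in Q$, a radius $r_h$ equal to one of the numbers $r_A$, a set $\Gamma_h$ of walks that meet the ball $B_h=B(a_h,2r_h)$, and a family $\mathcal C_h$ of regular cuts of mass $m_h>0$, such that:
\begin{itemize}
\item[(H1)] for each $A\in\mathcal C_h$ we have $B_A\subset B_h$, and the $h$-outer steps crossing $A$ have weight at most $\mu(A)/10$;
\item[(H2)] $m_h\geq\beta r_h\,\omega(\Gamma_h)$.
\end{itemize}
Here a step is \emph{$h$-inner} if it lies in $B_h$ and its walk belongs to $\Gamma_h$, and \emph{$h$-outer} otherwise.
\end{definition}

\begin{lemma}\label{lm:hub}
Let $\mathcal U$ be a family of regular cuts with $m(\mathcal U)\geq\theta E/16$ and $r_A\leq D$ for all $A\in\mathcal U$. Then there are $A\in\mathcal U$ and a hub $h$ with $a_h\in B_A$, $r_h=r_A$ and $\mathcal C_h\subset\mathcal U$.
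\end{lemma}

\begin{proof}
All cuts in this proof belong to $\mathcal U$. Say that $\gamma$ \emph{exits} $A$ if it starts in $A$, has a step crossing $A$, and its first such step lies in $B_A$. In that case, let $t_\gamma(A)$ be the position on $\gamma$ of the initial point of that step. The walks exiting $A$ have weight between $\mu(A)/2$ and $\lambda(A)$. If $\gamma$ exits both $A$ and $A'$, we write $A'\preccurlyeq_\gamma A$ when
$$r_{A'}\leq r_A\qquad\text{and}\qquad t_\gamma(A)-r_A\leq t_\gamma(A')\leq t_\gamma(A).$$

Fix $\gamma$, and call a cut $A$ exited by $\gamma$ \emph{sparse} if $\nu\{A':A'\preccurlyeq_\gamma A\}<\varepsilon r_A$. We claim that the sparse cuts have measure at most $2\varepsilon(\ell_\gamma+D)$. Go through them in decreasing order of $t_\gamma$, and select each one that is not $\preccurlyeq_\gamma$ a cut selected before. Denote the selected cuts by $A_1,A_2,\dots$, and put $t_i=t_\gamma(A_i)$ and $J_i=[t_i-r_{A_i},t_i]$. The sparse cuts have measure at most $\varepsilon\sum|J_i|$. If $t_{i+1}\in J_i$ then $|J_{i+1}|\geq2|J_i|$, and the intervals $J_i$ with the remaining indices are disjoint subsets of $[-D,\ell_\gamma]$. Hence $\sum|J_i|\leq2(\ell_\gamma+D)$, which proves the claim. It follows that
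\begin{equation}\label{eq:triples}
\sum_\gamma\omega_\gamma\iint_{A'\preccurlyeq_\gamma A}\frac{d\nu(A')\,d\nu(A)}{r_A}\geq\varepsilon\Big(\frac{\theta E}{32}-2\varepsilon E\Big)=2\varepsilon^2E.
\end{equation}

Call the pair $(A,A')$ \emph{bad} if the steps that cross $A'$, lie in $B_{A'}$ and have their initial point outside of $A$ have weight greater than $\mu(A')/20$. Fix $A'$ and a walk $\gamma$ exiting it, and let $x\in B_{A'}$ be the point at position $t_\gamma(A')$. If $A'\preccurlyeq_\gamma A$, then $x\in A$ and $r_A\geq\Lambda s_{A'}$. By Markov's inequality,
$$\nu\{A:x\in A\text{ and }(A,A')\text{ is bad}\}\leq\frac{\lambda(A')\,Cs_{A'}}{\mu(A')/20}\leq20NCs_{A'}.$$
By \eqref{eq:lambda}, bad pairs contribute at most $20NC^2E/\Lambda=\varepsilon^2E$ to \eqref{eq:triples}. Since $m(\mathcal U)\leq CE$, there is therefore a cut $A$ with
$$\sum_\gamma\omega_\gamma\,\nu\{A':A'\preccurlyeq_\gamma A\text{ and }(A,A')\text{ is not bad}\}\geq\frac{\varepsilon^2}C\,r_A\,\mu(A).$$
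Let $\mathcal C_h$ consist of all cuts $A'$ that appear here, so that the left-hand side is at most $Nm_h$. Choose $a_h\in B_A$, put $r_h=r_A$, and let $\Gamma_h$ consist of the walks that meet $A\cap B_h$. Then $\omega(\Gamma_h)\leq\lambda(A)\leq N\mu(A)$, which gives (H2). For $A'\in\mathcal C_h$, the set $B_{A'}$ is contained in $B(a_h,s_A+r_A+s_{A'})\subset B_h$. An $h$-outer step either does not lie in $B_{A'}$ or starts outside of $A$, and (H1) follows.
\end{proof}

\begin{lemma}\label{lm:tree}
Let $\mathcal H$ be a set of hubs with pairwise disjoint families $\mathcal C_h$ and total mass $m=\sum m_h\geq\theta E/16$. Then there is an $18C/\zeta$-treelike set $Z\subset Q$ such that the hubs $h\in\mathcal H$ with $d(a_h,Z)\leq r_h$ have total mass at least $\eta\beta\zeta m/(80C^2)$.
\end{lemma}

\begin{proof}
\textbf{Step 1: a function for each hub.} Put $g_h(x)=\nu\{A\in\mathcal C_h:x\in A\}$. Let $\phi_h$ be obtained by truncating $g_h$ to the interval $[\min_{B_h}g_h,\max_{B_h}g_h]$ and then subtracting $\min_{B_h}g_h$. We have
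\begin{equation}\label{eq:phi}
0=\phi_h(o)\leq\phi_h\leq4Cr_h,\qquad\sum_h|\phi_h(x)-\phi_h(y)|\leq Cd(x,y).
\end{equation}
By (H1), the weighted variation of $g_h$ over the $h$-outer steps is at most $m_h/10$, and hence so is that of $\phi_h$. Both functions have the same increments on $h$-inner steps, and $\mu(g_h)=m_h$. Thus $\mu(\phi_h)\geq\frac8{10}m_h$.

Select each hub independently with probability $\eta$. The selected hubs and the points of $Q$ will be called \emph{nodes}. When we evaluate a function or a distance at a hub $h$, we mean its value at $a_h$. If the node $u$ is a point, we set $\phi_u=0$ and $r_u=0$. For nodes $u,v$ define
$$e(u,v)=\sum_{\substack{h\text{ selected}\\h\neq u,v}}|\phi_h(u)-\phi_h(v)|,$$
and define the \emph{gain} and the \emph{charge} of moving from $u$ to $v$ as
$$b(u,v)=\phi_v(u),\qquad c(u,v)=\phi_u(v)+e(u,v)+\zeta\big(d(u,v)+r_u\big).$$

\medskip
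\textbf{Step 2: gains exceed charges along the walks.} For $\gamma\in\Gamma_h$, let $J_{\gamma,h}$ be the interval of positions between the first and last visits of $\gamma$ to $B_h$. As $\gamma$ has been straightened, $|J_{\gamma,h}|\leq4r_h/\delta$. Order $\mathcal H$ linearly by radius, breaking ties arbitrarily. A selected hub $h$ is \emph{kept} on $\gamma\in\Gamma_h$ if $J_{\gamma,h}$ meets no interval $J_{\gamma,h'}$ of a larger selected hub $h'$. The intervals of the kept hubs are disjoint. List those hubs as $u_1,\dots,u_k$ in their order along $\gamma$, put $u_0=\gamma^-$ and $u_{k+1}=\gamma^+$, and let
$$S_\gamma=\sum_{i=0}^k\big(b(u_i,u_{i+1})-c(u_i,u_{i+1})\big)-\zeta D.$$
We will show that $\EE\sum\omega_\gamma S_\gamma\geq\eta m/4$.

Let $\tilde\gamma$ be the walk obtained by replacing the interval of each kept hub $h$ by two steps through $a_h$, of total length at most $4r_h$. For selected $h$, let $V_{\gamma,h}$ be the variation of $\phi_h$ along $\tilde\gamma$, omitting these two steps if $h$ is kept. The terms of $S_\gamma$ that involve $\phi_h$ add up to at least $\phi_h(u_{i-1})-\phi_h(u_{i+1})-V_{\gamma,h}$ if $h=u_i$, and to at least $-V_{\gamma,h}$ if $h$ is not kept on $\gamma$. In both cases they add up to at least
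$$\phi_h(\gamma^-)-\phi_h(\gamma^+)-2V_{\gamma,h}.$$
Three kinds of steps contribute to $\EE\sum_\gamma\omega_\gamma\sum_{h\text{ selected}}V_{\gamma,h}$.
\begin{itemize}
\item The $h$-outer steps contribute at most $\eta m/10$.
\item The steps inserted for other hubs $h'$ contribute at most $\eta^2\sum_{h'}4Cr_{h'}\omega(\Gamma_{h'})$, by independence and \eqref{eq:phi}.
\item The $h$-inner steps of $\gamma$ contribute only if $J_{\gamma,h}$ meets $J_{\gamma,h'}$ for some larger selected $h'$. For fixed $\gamma$ and $h'$, all such $J_{\gamma,h}$ are contained in one interval of length $12r_{h'}/\delta$. So these steps contribute at most $\eta^2\sum_{h'}12Cr_{h'}\omega(\Gamma_{h'})/\delta$.
\end{itemize}
Since $\sum r_h\omega(\Gamma_h)\leq m/\beta$ by (H2), we obtain
$$\EE\sum_\gamma\omega_\gamma S_\gamma\geq\frac8{10}\eta m-2\Big(\frac{\eta m}{10}+\frac{16C\eta^2m}{\delta\beta}\Big)-\zeta\Big(E+\frac{5\eta m}\beta\Big)\geq\frac{\eta m}4.$$
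Fix a selection with $\sum\omega_\gamma S_\gamma\geq\eta m/4$, and discard the hubs that are not selected.

\medskip
\textbf{Step 3: a forest.} Put $F(z)=\zeta D$ for every point $z$. For a hub $u$, consider all finite sequences $u=u_0,u_1,\dots,u_k$ of nodes in which consecutive terms are distinct and $u_k$ is the only point. Let $F(u)$ be the infimum of the numbers $f_0$ given by $f_k=\zeta D$ and $f_i=c(u_i,u_{i+1})+(f_{i+1}-b(u_i,u_{i+1}))_+$. This recursion is monotone and continuous, so
\begin{equation}\label{eq:bellman}
F(u)=\min_{v\neq u}\Big(c(u,v)+\big(F(v)-b(u,v)\big)_+\Big).
\end{equation}
Choose a minimizing node $v$ as the \emph{parent} of $u$.

The parent relation has no cycles. Indeed, along a simple cycle $(u_i)$, \eqref{eq:bellman} would give $\sum b\geq\sum c$. On the other hand, $\phi_{u_i}(u_{i-1})-\phi_{u_i}(u_{i+1})$ is at most the variation of $\phi_{u_i}$ over the edges of the cycle not incident to $u_i$. Summing over $i$ and using $r_{u_i}>0$ gives $\sum b<\sum c$. We thus have a forest whose roots are the points of $Q$.

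Call a hub $h$ \emph{good} if $F(h)\leq4Cr_h$. By \eqref{eq:phi}, the quantity $(F(v)-b(u,v))_+$ exceeds $F(v)-b(u,v)$ by at most $4Cr_v$, and the two are equal unless $v$ is a good hub. Applying \eqref{eq:bellman} along the sequence that defines $S_\gamma$ and telescoping, we get
$$S_\gamma\leq4C\sum\{r_h:h\text{ is good and kept on }\gamma\}.$$
By Step 2 and (H2), the good hubs have total mass at least $\eta\beta m/(16C)$.

For a root $z$, let $\Phi_z$ be the sum of $\phi_h$ over the hubs in the tree of $z$. By \eqref{eq:phi} we have $\sum_z\Phi_z(z')\leq CD$ for every $z'$. Join two distinct roots $z,z'$ if $\Phi_z(z')>\zeta D/2$ or $\Phi_{z'}(z)>\zeta D/2$. In the resulting graph, any $k$ vertices span at most $2Ck/\zeta$ edges, so there is a proper coloring with at most $5C/\zeta$ colors. Let $\mathcal G$ be the set of good hubs whose roots have a given color, chosen so that $\mathcal G$ has total mass at least $\eta\beta\zeta m/(80C^2)$.

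Go through $\mathcal G$ in increasing order, and retain $h$ unless a hub retained before is within distance $r_h$ of it. Let $Z$ be the set of centers of the retained hubs, which we identify with those hubs. Then $d(a_h,Z)\leq r_h$ for all $h\in\mathcal G$. For distinct $x,y\in Z$ we have $r_x,r_y<d(x,y)$, whence
\begin{equation}\label{eq:Fxy}
F(x)+F(y)\leq8Cd(x,y).
\end{equation}

\medskip
\textbf{Step 4: $Z$ is treelike.} Give each edge $uv$ of the forest the length $d(u,v)$, and join all roots to one new vertex by edges of length $D$. This is a dominating tree $T$ for $Z$.

Let $x\neq y\in Z$. The \emph{legs} of $x$ and $y$ are the paths from them to their first common ancestor in the forest, or to their roots if these are different. Let $x=u_0,\dots,u_k$ be the leg of $x$. Iterating \eqref{eq:bellman} and dropping nonnegative terms, we get
\begin{equation}\label{eq:leg}
\zeta\sum_{i<k}d(u_i,u_{i+1})\leq F(x)+\sum_{0<i<k}\big(\phi_{u_i}(u_{i-1})-\phi_{u_i}(u_{i+1})\big)-\sum_{i<k}e(u_i,u_{i+1}).
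\end{equation}
If $u_k$ is a root, then $\zeta D$ may be added to the left-hand side. The same holds for $y$.

Suppose first that the legs meet. For $h=u_i$ with $0<i<k$, the difference $\phi_h(u_{i-1})-\phi_h(u_{i+1})$ is at most $|\phi_h(x)-\phi_h(y)|$ plus the variation of $\phi_h$ over the edges of both legs that are not incident to $h$. When we add \eqref{eq:leg} for the two legs, these variations are cancelled by the terms $e$. Therefore $\zeta d_T(x,y)\leq9Cd(x,y)$ by \eqref{eq:phi} and \eqref{eq:Fxy}.

Suppose now that the legs end at different roots $z,z'$. The bound for a hub $h$ in the leg of $x$ acquires the extra term $\phi_h(z')-\phi_h(z)\leq\phi_h(z')$, and these terms add up to at most $\Phi_z(z')\leq\zeta D/2$. The other leg is symmetric. Hence
$$\zeta d_T(x,y)\leq9Cd(x,y)+\zeta D\leq9Cd(x,y)+\tfrac12\zeta d_T(x,y).$$
In both cases, $d_T(x,y)\leq18Cd(x,y)/\zeta$.
\end{proof}

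\begin{proof}[Proof of Proposition \ref{pr:split}]
Build a set $\mathcal H$ of hubs as follows: as long as there is a hub none of whose cuts has been used, add one of least possible radius. Next, as long as the hubs in $\mathcal H$ that are still unmarked have total mass at least $\theta E/16$, apply Lemma \ref{lm:tree} to them, and mark those satisfying $d(a_h,Z)\leq r_h$. Since the total mass is at most $CE$, this produces $18C/\zeta$-treelike sets $Z_1,\dots,Z_n$ with $n\leq1280C^3/(\theta\eta\beta\zeta)$. Put also $Z_0=\{o\}$.

Let $\mathcal U$ be the family of regular cuts that are not captured by any $Z_i$ and do not belong to $\mathcal C_h$ for any unmarked $h\in\mathcal H$. They satisfy $r_A\leq D$, as they are not captured by $Z_0$. Suppose that $m(\mathcal U)\geq\theta E/16$, and let $A$ and $h$ be given by Lemma \ref{lm:hub}. By the construction of $\mathcal H$, some $A'\in\mathcal C_h$ belongs to $\mathcal C_{h'}$ for a hub $h'\in\mathcal H$ with $r_{h'}\leq r_A$. This hub is marked because $A'\in\mathcal U$. Since $B_{A'}\subset B_h\cap B_{h'}$, for some $i$ we have
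$$d(a_h,Z_i)\leq2r_A+3r_{h'}\leq10\Lambda s_A.$$
So $Z_i$ captures $A$, a contradiction.

By \eqref{eq:regular}, the captured cuts therefore have mass at least $\theta E/8$, and one of the sets $Z_i$ captures mass at least $\theta E/(8(n+1))$. The conclusion follows from \eqref{eq:capture}, since all of our constants and their inverses are polynomially bounded in $C/\theta$.
\end{proof}

\section{$L_1$-distortion and stochastic embeddings into trees}\label{sec:main}

Fix $C>c_1(\F(M))$, a cut measure $\nu$ as in Lemma \ref{lm:cuts}, and the number $P$ from Lemma \ref{lm:pad}. Properties \eqref{eq:embedding} and \eqref{eq:pad} are inherited by subsets of $M$. We first treat weights that satisfy an isoperimetric condition.

\begin{proposition}\label{pr:block}
There is $K=K(C,P)\leq(CP)^{O(1)}$ with the following property. Let $w$ be a weight on $M$, and let $X\subset M$ have at least two points and satisfy
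\begin{equation}\label{eq:iso}
2w(\partial X)\diam(X)\leq\len(X),\qquad\len(S)\leq2w(\partial S)\diam(S)\quad(S\subsetneq X).
\end{equation}
Then $X$ has a dominating tree $T$ with cost at most $K\len(X)$ and $d_T\leq K\diam(X)$ on $X$.
\end{proposition}

\begin{proof}
The constants of Section \ref{sec:split} are no longer in use. We set
$$\varepsilon=\frac1{300P},\quad\alpha=\frac1{256CP},\quad\theta=\frac{\varepsilon\alpha}{256P},\quad L=L(C,\theta),\quad\tau=\min\Big\{\frac1L,\frac\varepsilon{8P}\Big\}.$$

\medskip
\textbf{Step 1: nested partitions and their tree.} We construct random partitions $\mathcal P_0=\{X\},\mathcal P_1,\dots$ of $X$, each refining the previous one. Every piece $Q$ has a \emph{scale} $D_Q\geq\diam(Q)$, starting with $D_X=\diam(X)$.

Given $\mathcal P_g$, we will choose in Step 3 a nonempty $L$-treelike set $Z_Q\subset Q$ for each $Q\in\mathcal P_g$. Put $\rho_g(x)=d(x,Z_Q)$ for $x\in Q$. The points of $Z_Q$ become singleton pieces of scale $0$. The rest of $Q$ is divided into the layers $\{2^{j+U}\leq\rho_g<2^{j+1+U}\}$, $j\in\mathbb Z$, where $U$ is uniform in $[0,1)$. Layer $j$ is then divided into pieces of scale $\tau2^j$ by an independent partition from Lemma \ref{lm:pad} with $\Delta=\tau2^j$. These pieces are the \emph{children} of $Q$.

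The child containing $x$ has scale at most $\tau\rho_g(x)\leq\tau D_Q\leq D_Q/2$. In particular, after a bounded number of generations all pieces are singletons of scale $0$, and we stop there. If $\rho_g(x)>0$ then, conditionally on the previous generations,
\begin{equation}\label{eq:whitney}
\PP\big(B(x,u)\cap Q\not\subset\mathcal P_{g+1}(x)\big)\leq\frac{8Pu}{\tau\rho_g(x)}.
\end{equation}
Indeed, we may assume $u\leq\rho_g(x)/2$. The ball then meets two layers with probability at most $4u/\rho_g(x)$, and the layer of $x$ has $\Delta\geq\tau\rho_g(x)/4$.

For each piece $Q$ of each generation, take a separate tree $T_Q$ witnessing that $Z_Q$ is $L$-treelike, with a root $z_Q\in Z_Q$. For each child $W$ of $Q$, join the root of $T_W$ to the vertex of $T_Q$ that represents a nearest point of $Z_Q$ to $z_W$, by an edge of length $d(z_W,Z_Q)$. Identify the points of $X$ with their copies in the last generation. By the triangle inequality, the result is a dominating tree $T$ for $X$. A geometric sum shows that each $x\in Q$ is within $T$-distance $4LD_Q$ of the root of $T_Q$. So $d_T\leq8L\diam(X)$ on $X$. Moreover, if $x,y\in Q\in\mathcal P_g$ lie in different children, then
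$$d_T(x,y)\lesssim L\big(\rho_g(x)+\rho_g(y)+d(x,y)\big)\lesssim L\big(\rho_g(x)+d(x,y)\big).$$
Put $\ell_g=\sum_{Q\in\mathcal P_g}\len(Q)$ and $\Sigma=\sum_g\EE\,\ell_g$. By \eqref{eq:whitney} with $u=d(x,y)$, the expected cost of $T$ is $\lesssim LP\Sigma/\tau$. It remains to choose the sets $Z_Q$ so that $\Sigma\leq(CP)^{O(1)}\ell_0$.

\medskip
\textbf{Step 2: flows inside the pieces.} Let $Q\in\mathcal P_g$ have positive scale, and put $r_Q=\varepsilon D_Q$ and $u_Q=r_Q/(8P)$. Distinguish one endpoint $x$ in each pair $\{x,y\}$, once and for all. Call a pair in $Q$ \emph{exposed} if $d(x,y)>u_Q$ or $B(x,2u_Q)\cap X\not\subset Q$, and let $e_Q$ be the contribution of the exposed pairs to $\len(Q)$.

For $V\subset Q$ put $V^\circ=\{x\in V:d(x,X\setminus V)>u_Q\}$. By \eqref{eq:pad} with $\Delta=r_Q$ and $u=2u_Q$, there is an $r_Q$-bounded partition of $Q$ into \emph{cells} $V$ such that
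$$\sum_V\len(V^\circ)\geq\tfrac34\big(\len(Q)-e_Q\big).$$
The cells are auxiliary and unrelated to the children of $Q$. They are proper subsets of $X$, so \eqref{eq:iso} gives $w(\partial S)\geq\len(V^\circ)/(2r_Q)$ whenever $V^\circ\subset S\subset V$. By the max-flow min-cut theorem, there is a family of walks of total weight $\len(V^\circ)/(2r_Q)$ that respects the capacities $w$, in which each walk starts in $V^\circ$ and stops at its first point outside of $V$. Discard the walks that end outside of $Q$, and halve the remaining weights. Call the result $\Gamma_V$, and let $\Gamma_Q$ be the union of these families over the cells of $Q$. For pieces of scale $0$ we put $\Gamma_Q=\emptyset$ and $u_Q=e_Q=0$.

A pair is used by at most two cells, so $\Gamma_Q$ respects the capacities $w$. It follows that
\begin{equation}\label{eq:EQ}
\sum_{\gamma\in\Gamma_Q}\omega_\gamma(\ell_\gamma+D_Q)\leq\len(Q)+\frac{\len(Q)}{4\varepsilon}\leq E_Q:=\frac{\len(Q)}\varepsilon.
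\end{equation}
The discarded walks had total weight at most $w(\partial Q)$. Hence $f_g=\sum_{Q\in\mathcal P_g}u_Q\,\omega(\Gamma_Q)$ satisfies
\begin{equation}\label{eq:fg}
16Pf_g\geq\sum_{Q\in\mathcal P_g}\Big(\tfrac38\big(\len(Q)-e_Q\big)-\varepsilon D_Q\,w(\partial Q)\Big).
\end{equation}

We now sum the error terms over all generations. A pair in $Q$ with $d(x,y)>u_Q\geq\tau D_Q$ is separated in the next generation, so such pairs contribute at most $\ell_0$ to $\sum_g\sum_Qe_Q$. If a pair is exposed in generation $g$ for the other reason, then there is $j<g$ such that $B(x,2u_Q)\cap\mathcal P_j(x)\not\subset\mathcal P_{j+1}(x)$. Here $\rho_j(x)>0$ and
$$2u_Q\leq\frac\varepsilon{4P}\,2^{-(g-j-1)}\tau\rho_j(x).$$
By \eqref{eq:whitney}, this event has conditional probability at most $2\varepsilon\,2^{-(g-j-1)}$ given the first $j$ generations. Therefore
$$\EE\sum_g\sum_{Q\in\mathcal P_g}e_Q\leq\ell_0+4\varepsilon\Sigma.$$
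Similarly, a pair that is separated in passing from $\mathcal P_j$ to $\mathcal P_{j+1}$ contributes at most $2\tau(\rho_j(x)+\rho_j(y))w_{xy}$ to $\sum_g\sum_QD_Qw(\partial Q)$. The pairs that leave $X$ contribute at most $2\diam(X)w(\partial X)\leq\ell_0$. Applying \eqref{eq:whitney} at both endpoints, we get
$$\EE\sum_g\sum_{Q\in\mathcal P_g}D_Q\,w(\partial Q)\leq\ell_0+32P\Sigma.$$
Substitution in \eqref{eq:fg} shows that, however the sets $Z_Q$ are chosen,
\begin{equation}\label{eq:flux}
16P\sum_g\EE f_g\geq\tfrac14\Sigma-\ell_0.
\end{equation}

\medskip
\textbf{Step 3: the potential.} Fix $g$ and $\mathcal P_g$. For each cell $V$ of each $Q\in\mathcal P_g$, put
$$\mu_V=\sum_{\gamma\in\Gamma_V}\omega_\gamma(\delta_{\gamma^-}-\delta_{\gamma^+}),\qquad\psi_V=\min\{u_Q,d(\cdot,X\setminus V)\}.$$
Then $\mu_V(\psi_V)=u_Q\,\omega(\Gamma_V)$. Let $\sigma_V$ be independent uniform signs. The functions $\psi_V$ have disjoint supports in $X$, so $\sum\sigma_V\psi_V$ is $2$-Lipschitz on $X$, and hence $\EE\norm{\sum\sigma_V\mu_V}\geq f_g/2$. The measures $\mu_Q=\sum_{V\subset Q}\sigma_V\mu_V$ are independent and symmetric, so $\EE|\sum_Q\mu_Q(A)|\leq\EE(\sum_Q\mu_Q(A)^2)^{1/2}$ for every $A$. By \eqref{eq:embedding}, we can fix the signs so that
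\begin{equation}\label{eq:square}
\int\Big(\sum_{Q\in\mathcal P_g}\mu_Q(A)^2\Big)^{1/2}d\nu(A)\geq\frac{f_g}2.
\end{equation}
Reverse the walks of $\Gamma_V$ when $\sigma_V=-1$. Then $\mu_Q$ is the measure associated with $\Gamma_Q$ in Section \ref{sec:split}. Define
$$\lambda_Q(A)=\sum_{x\in Q\cap A,\ y\in Q\setminus A}w_{xy},\qquad R_g(A)=\Big(\sum_{Q\in\mathcal P_g}\lambda_Q(A)^2\Big)^{1/2},\qquad\Phi_g=\int R_g\,d\nu.$$
Note that $\Phi_g\leq C\ell_g$ and $|\mu_Q(A)|\leq\lambda_Q(A)$. The measure $d\nu_Q=(\lambda_Q/R_g)\,d\nu$, with $0/0=0$, is dominated by $\nu$ and thus induces a $C$-Lipschitz cut measure on $Q$. We apply the inequality $t^2/R_g\geq2\alpha t-\alpha^2R_g$ to the integrand $t$ of \eqref{eq:square}, and obtain
\begin{equation}\label{eq:served}
\sum_{Q\in\mathcal P_g}\int|\mu_Q(A)|\,d\nu_Q\geq\alpha f_g-\alpha^2C\ell_g.
\end{equation}

If $\int|\mu_Q(A)|\,d\nu_Q\geq\theta E_Q>0$, let $Z_Q$ be given by Proposition \ref{pr:split} for $\Gamma_Q$, $\nu_Q$, $D_Q$ and $E_Q$, which is allowed by \eqref{eq:EQ}. Otherwise let $Z_Q$ be a single point of $Q$. Every child $W$ of $Q$ is small in the sense of Section \ref{sec:split}, and $\Gamma_Q$ respects $w$, so $\lambda_Q-\max_W\lambda_W\geq\spl_{Z_Q,L}$. As $\int|\mu_Q(A)|\,d\nu_Q\leq CE_Q$, in both cases we have
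\begin{equation}\label{eq:drop}
\int\Big(\lambda_Q-\max_W\lambda_W\Big)\,d\nu_Q\geq\frac1{CL}\Big(\int|\mu_Q(A)|\,d\nu_Q-\theta E_Q\Big).
\end{equation}
On the other hand, $\sum_W\lambda_W^2\leq\lambda_Q\max_W\lambda_W$, and therefore
$$R_g-R_{g+1}\geq\frac{R_g^2-R_{g+1}^2}{2R_g}\geq\frac12\sum_{Q\in\mathcal P_g}\frac{\lambda_Q}{R_g}\Big(\lambda_Q-\max_W\lambda_W\Big).$$
Integrating this and using \eqref{eq:served} and \eqref{eq:drop}, we get
$$2CL(\Phi_g-\Phi_{g+1})\geq\alpha f_g-\Big(\alpha^2C+\frac\theta\varepsilon\Big)\ell_g=\alpha\Big(f_g-\frac{\ell_g}{128P}\Big).$$
Finally, we sum over $g$, take expectations and apply \eqref{eq:flux}:
$$2C^2L\,\ell_0\geq\alpha\Big(\frac\Sigma{128P}-\frac{\ell_0}{16P}\Big).$$
Thus $\Sigma\lesssim C^3P^2L\,\ell_0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $K$ be as in Proposition \ref{pr:block}. We prove by induction on $|S|$ that every weight $w$ on a set $S\subset M$ admits a dominating tree with cost at most $3K\len(S)$. This is trivial for $|S|=1$. Otherwise, let $X\subset S$ be minimal among the sets with at least two points such that $2w(\partial X)\diam(X)\leq\len(X)$. Such sets exist, as $S$ is one. By minimality, \eqref{eq:iso} holds in the ambient space $S$. Let $T_X$ be the tree given by Proposition \ref{pr:block}.

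Pick $z\in X$. Collapse $X$ to $z$ to obtain a weight $w'$ on $S'=(S\setminus X)\cup\{z\}$. Its total length $\ell'$ satisfies
$$\ell'\leq\len(S)-\len(X)+w(\partial X)\diam(X)\leq\len(S)-\tfrac12\len(X).$$
By induction, $S'$ has a dominating tree with cost at most $3K\ell'$. Gluing it to $T_X$ at $z$ gives a dominating tree for $S$, with cost at most
$$3K\ell'+K\len(X)+K\diam(X)w(\partial X)\leq3K\ell'+\tfrac32K\len(X)\leq3K\len(S).$$
Lemma \ref{lm:minimax} now yields $\STD(M)\leq24K$, which is the desired inequality. The last assertion of the theorem follows from this and \eqref{eq:known}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:l1}]
By Theorem \ref{th:main}, we may fix a finite $K>\STD(M)$. Let $S\subset M$ be finite, and take trees $T$ with probabilities $p_T$ as in Definition \ref{def:std}; finitely many suffice. The identity of $\F(S)$ factors through the $\ell_1$-sum of the spaces $\F(S,d_T)$, by means of $\mu\mapsto(p_T\mu)_T$ followed by summation. These operators have norms at most $K$ and $1$, and each $\F(S,d_T)$ is isometric to $\ell_1^{|S|-1}$.

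By \cite[Lemma 4.2]{Kal04}, the identity of $\F(M)$ factors through the $\ell_1$-sum of the spaces $\F(B(o,2^k))$, $k\in\mathbb Z$, where $o$ is a base point. These balls are finite, so it factors through $\ell_1$. Thus $\F(M)$ is isomorphic to an infinite-dimensional complemented subspace of $\ell_1$, and hence to $\ell_1$ by Pe\l czy\'nski's theorem \cite{Pel60}.
\end{proof}

\section{$L_1$-distortion and separation modulus}\label{sec:sep}

We keep $C$ and $\nu$ from Lemma \ref{lm:cuts}, and fix a weight $w$ on $M$. The \emph{price} of a partition of $S\subset M$ is the total weight of the pairs in $S$ that it separates. The next lemma takes the square root of a covering number at a moderate price. The random cells in its proof are those of \cite{CKR04,MN07}.

\begin{lemma}\label{lm:sqrt}
Let $0<u\leq D$ and $\theta=u/(8CD)$. Suppose that $S\subset M$ has diameter at most $D$ and is covered by $N$ balls of radius $\rho$. Then $S$ has a partition with price at most $24CD\len(S)/u^2$, each of whose members is covered by at most $2\theta^{-2}\sqrt N$ balls of radius $\rho+2u$.
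\end{lemma}

\begin{proof}
Restrict $w$ and $\nu$ to $S$, and put $m(x)=\sum_{y\in S}w_{xy}d(x,y)$. If $m(S)=0$, we partition $S$ into singletons. Otherwise, it is enough to find one nonempty $A'\subset S$ with the required cover and
\begin{equation}\label{eq:folner}
w(\partial A')\leq12CD\,m(A')/u^2.
\end{equation}
Indeed, we may then remove $A'$ and repeat, and $m(S)=2\len(S)$.

Let $c_1,\dots,c_N$ be the centers of the given balls. Choose $j\in\{0,1\}$ and an ordering of the centers, uniformly and independently. Let $V_i$ consist of those $x\in S$ such that $d(x,c_i)\leq\rho+ju$ and $c_i$ is the first center in $B(x,\rho+(j+1)u)$. Distinct sets $V_i$ are at distance greater than $u$. If $n_j$ is the number of centers in $B(x,\rho+ju)$, then $x$ belongs to some $V_i$ with probability
$$p(x)=\frac12\Big(\frac{n_0}{n_1}+\frac{n_1}{n_2}\Big)\geq p:=\frac1{2\sqrt N}.$$
Define measures $m_i(x)=1_{V_i}(x)m(x)/p(x)$, so that $\EE\sum_im_i=m$.

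Fix $o\in S$ and assume that no cut contains $o$. For independent uniform signs $\sigma_i$, we test $\mu=\sum\sigma_i(m_i-m_i(S)\delta_o)$ against the $1$-Lipschitz function $\sum\sigma_i(u/2-d(\cdot,V_i))_+$. At most one summand of the latter is nonzero at $o$, so
$$\EE_\sigma\norm\mu\geq\frac u2\Big(\sum_im_i(S)-\max_im_i(S)\Big).$$
Let $\nu'$ be $\nu$ plus an atom of size $D$ at the cut $S$. By \eqref{eq:embedding},
\begin{equation}\label{eq:test}
\int\EE\Big(\sum_im_i(A)^2\Big)^{1/2}d\nu'\geq\frac u2\,m(S).
\end{equation}
We also have $\int m(A)\,d\nu'\leq2CD\,m(S)$ and $\int w(\partial A)\,d\nu'\leq Cm(S)$.

Given $A$, successively remove from it balls $B(c_i,\rho+u)$ that contain more than $\theta^2p\,m(A)$ of the remaining $m$-mass. Let $I_A$ be the set of centers used and $A^*$ the part removed, so that $|I_A|\leq2\theta^{-2}\sqrt N$. Since $m_i(A\setminus A^*)\leq\theta^2m(A)$ for all $i$, the integrand in \eqref{eq:test} is at most $m(A^*)+\theta m(A)$. Therefore $\int m(A^*)\,d\nu'\geq u\,m(S)/4$.

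Take $t$ uniformly in $[0,u]$, and put $A_t=\{x\in A:d(x,I_A)\leq\rho+u+t\}$. Then $A_t\supset A^*$ and $\EE\,w(\partial A_t)\leq w(\partial A)+m(A)/u$. Hence $\int\EE\,w(\partial A_t)\,d\nu'\leq3CD\,m(S)/u$, and one of the nonempty sets $A_t$ satisfies \eqref{eq:folner}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:loglog}]
Put $k=\lceil\log_2\log_2n^4\rceil$. A set $S\subset M$ of diameter at most $D$ is covered by $n^4$ balls of radius $D/16$. Apply Lemma \ref{lm:sqrt} with $u=D/(32k)$ in $k$ rounds, each time to all current members. This gives a partition of $S$ with price $\lesssim Ck^3\len(S)/D$. Each member is covered by at most
$$4\theta^{-4}(n^4)^{2^{-k}}\leq8\theta^{-4}\lesssim(Ck)^4$$
balls of radius $D/8$. Divide each member by successively removing the concentric balls with a uniformly random radius in $[D/8,D/4]$. Each of these balls separates a pair $x,y$ with probability at most $8d(x,y)/D$. We conclude that $S$ has a $D/2$-bounded partition with price $\lesssim(Ck)^4\len(S)/D$.

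Given $\Delta>0$, apply this for $D=2^i\Delta$, with $i$ decreasing from a sufficiently large value to $1$. We obtain a $\Delta$-bounded partition of $M$ with price $\lesssim(Ck)^4\len(M)/\Delta$. As the weight was arbitrary, the minimax theorem gives a random $\Delta$-bounded partition that separates each pair $x,y$ with probability $\lesssim(Ck)^4d(x,y)/\Delta$. This proves the first assertion. The second one follows from Theorem \ref{th:main} and \eqref{eq:known}.
\end{proof}

\end{document}
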